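\documentclass[aps,prb]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{Quantum critical point of the transverse Ising spin glass for arbitrary spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the zero-temperature transition of the Sherrington-Kirkpatrick model in a transverse field for every spin $S$. We prove that there is a single critical field $\Gamma_c$, at which the susceptibility of the minimal solution of a one-spin equation equals $1/J$. Neither the replica trick nor the static approximation is used. Correlation inequalities turn this criterion into explicit two-sided bounds for each $S$ and into the expansion $\Gamma_c/J=2-(44\sqrt2/15\pi-1)/S+O(S^{-2})$. For $S=1/2$ the bounds give $\Gamma_c<1.61J$, which excludes the field-theoretical estimate $1.62J$.
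\end{abstract}
\maketitle

\section{Introduction}

The Sherrington-Kirkpatrick (SK) model \cite{SK} is the basic mean-field model of a spin glass. A strong transverse field $\Gamma$ destroys its order even at zero temperature. This quantum critical point is harder to locate than the classical one, because the imaginary-time autocorrelation of a spin must be found together with the order parameter. In replica theory the autocorrelation solves a one-spin equation,\cite{BM} and the paramagnet becomes unstable when its local susceptibility reaches $1/J$.\cite{YI,MH} Such a local criterion does not exclude an earlier first-order transition.

For spin $1/2$ the static approximation gives $\Gamma_c=2J$,\cite{static} whereas perturbative and numerical studies give about $1.5J$.\cite{YI,MH,num} Takahashi \cite{Tak} integrated out the nonstatic modes approximately and found $1.62J$. He also proposed the extension to arbitrary spin $S$, where the static approximation should improve as $S$ grows. Formal $1/S$ expansions exist for the nonrandom transverse Ising model.\cite{IK}

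The rigorous results known to us concern $S=1/2$. Leschke {\it et al.} \cite{LMRW} proved spin glass order at weak field. Manai and Warzel derived a Parisi formula \cite{MW1} and found the phase boundary of a modified, self-overlap-corrected model.\cite{MW2} For the original model they proved absence of order when $\Gamma>4J\tanh\beta\Gamma$,\cite{MW3} that is, $\Gamma>4J$ at zero temperature.

Here we determine the zero-temperature transition of the original model for all $S$. We prove that the one-spin criterion is exact, bound its solution for each $S$, and obtain the first quantum correction in closed form with a controlled remainder.

Section \ref{form} sets up the one-spin path integral and two methods for estimating it. Section \ref{SKT} states and proves the results for the SK model, and Sec.~\ref{conc} discusses their scope. The saddle point equations are derived in the Appendix.

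\section{Formulation for a single quantum spin}
\label{form}

\subsection{Path integral representation}

Following Griffiths,\cite{Gr} we build a spin $S$ from $n=2S$ Pauli spins $\sigma_\alpha$ and put $x=n^{-1/2}\sum_\alpha\sigma^z_\alpha$. Under the Hamiltonian $-\Gamma\sum_\alpha\sigma^x_\alpha$, the $z$ components become independent $\pm1$ paths that flip at rate $\Gamma$. We give the paths the additional weight
\begin{equation}
\exp\Big[\frac12\iint K(t-s)x(t)x(s)\,dt\,ds+h\int x(t)\,dt\Big],
\label{weight}
\end{equation}
where the kernel $K$ is even, bounded and nonnegative. Time runs over a circle of length $\beta$, or over $[-L,L]$ with free ends. After Trotter discretization this is a finite Ising ferromagnet, so the inequalities for such systems apply.

By Griffiths' inequalities, at $h=0$ the limit
\[
\F(K)(t)=\lim_{L\to\infty}\la x(0)x(t)\ra
\]
exists and increases with $K$. It is positive definite and lies between $g(t)=e^{-2\Gamma|t|}$ and $n$. The same inequalities give $\F(K)(t+s)\ge g(s)\F(K)(t)$. Hence $\F(K)$ is Lipschitz, and it tends to zero if it is integrable. Rescaling time gives
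\begin{equation}
\F_{b\Gamma}\big(b^2K(b\,\cdot)\big)(t)=\F_\Gamma(K)(bt).
\label{scale}
\end{equation}
We write $\|\cdot\|$ for the $L^1$ norm, $*$ for convolution and a hat for the Fourier transform. Thus $\|g\|=1/\Gamma$.

\subsection{Methods of estimation}

\subsubsection{Comparison of kernels}

The first tool is a Simon-Lieb inequality \cite{SL} in a form that allows a magnetic field.

\begin{lemma}
\label{comp}
Consider a finite Ising model with couplings $K^0+\Delta$, where $K^0,\Delta\ge0$, and fields of one sign. Let $C$ be its truncated two-point function. Let $C^0$ be the two-point function with couplings $K^0$ and no field. Then
\[
C_{ij}\le C^0_{ij}+\sum_{u,v}C^0_{iu}\tanh(\Delta_{uv})\,C_{vj}.
\]
\end{lemma}

{\it Proof.} We use random currents and the switching lemma,\cite{Aiz} treating $K^0$ and $\Delta$ as parallel edges. First let the fields vanish. Multiply $C_{ij}-C^0_{ij}$ by both partition functions. Switching shows that the result is the weight of the following pairs of currents: ${\bf n}_1$ has sources $\{i,j\}$; ${\bf n}_2$ is sourceless and lives on $K^0$ edges; and $j$ is outside the cluster $U$ of $i$ formed by the $K^0$ edges occupied by ${\bf n}_1+{\bf n}_2$.

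Since $U$ contains one source, some $\Delta$ edge $uv$ with $u\in U$ carries an odd current. Summing instead over even currents on that edge extracts a factor $\tanh\Delta_{uv}$. It changes the sources to $\{i,j\}\triangle\{u,v\}$ and leaves $U$ unchanged. As $u\in U$, a second switching gives $C^0_{iu}C_{vj}$.

Now represent the fields by a ghost site. Switching and conditioning on the cluster of the ghost give $C_{ij}=\E\,C^V_{ij}$.\cite{ABF} Here $V$ is the complement of that cluster in a sourceless double current, and $C^V$ is the zero-field function on $V$, extended by zero. Apply the zero-field inequality on $V$, bound the $K^0$ correlations by $C^0$, and average over $V$. $\square$

Suppose $\F(K^0)=D$, $\|D\|=\chi$ and $\delta=\|(K-K^0)_+\|<1/\chi$. Applying the lemma with reference kernel $\min(K,K^0)$ and iterating, we get
\begin{equation}
\|(\F(K)-D)_+\|\le\frac{\chi^2\delta}{1-\chi\delta}.
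\label{line}
\end{equation}
For $K^0=0$ this gives $\|\F(K)\|\le1/(\Gamma-\|K\|)$.

\subsubsection{Loop expansion}

Let $P_\alpha=(1-\sigma^x_\alpha)/2$ and $\sigma^z_\alpha=\sigma^+_\alpha+\sigma^-_\alpha$, where $\sigma^+_\alpha$ raises $P_\alpha$. Free ends correspond to the state with all $P_\alpha=0$, and the free Hamiltonian is $2\Gamma\sum_\alpha P_\alpha$.

Expand (\ref{weight}) at $h=0$ in powers of $K$. Each term is a set of disjoint segments on $n$ time lines, namely the intervals where $P_\alpha=1$. A segment of length $\ell$ has weight $g(\ell)$. Endpoints either sit at inserted operators or are joined in pairs by links of weight $K(t-s)/n$. Segments and links form open walks and closed loops. Summing over the loops that do not meet the insertions gives
\begin{equation}
\la O\ra=\sum_\Omega w(\Omega)A(\Omega).
\label{loop}
\end{equation}
Here $\Omega$ consists of the remaining walks and loops, and $w$ is the product of their weights. The factor $A$ vanishes if two segments of $\Omega$ overlap on a line. Otherwise it is the probability that the gas of loops avoids $\Omega$.

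Let $\rho=\la P_\alpha\ra$, and let $\nu$ be the density of lower endpoints on one line. The gas meets a given segment of length $\ell$ with probability at most $\rho+\nu\ell$. Setting $A=1$ gives Wick's theorem with the propagator
\[
G=g+g*K*g+g*K*g*K*g+\cdots .
\]
We will bound $1-A$ by counting overlaps, in the spirit of the skeleton inequalities.\cite{BFS}

\section{Application to the spin-$S$ Sherrington-Kirkpatrick model}
\label{SKT}

The Hamiltonian is
\begin{equation}
H=-\sum_{i<j}J_{ij}x_ix_j-2\Gamma\sum_{i=1}^NS^x_i,\qquad x_i=\sqrt{2/S}\,S^z_i,
\end{equation}
with independent centered Gaussian $J_{ij}$ of variance $J^2/N$. For $S=1/2$ it is the model of Ref.~\onlinecite{Tak} with zero mean coupling. Let $E_0$ be the ground state energy. We measure spin glass order by the largest Edwards-Anderson parameter among low-energy states:
\begin{equation}
q_N(\epsilon)=\E\max\Big\{\frac1N\sum_i\la x_i\ra_\psi^2:\ \la H\ra_\psi\le E_0+\epsilon N\Big\}.
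\end{equation}

The one-spin equation is $D=\F(J^2D)$. Iteration from $D=0$ increases to its minimal solution, which we call $D$. By induction, $D$ lies below every supersolution, meaning every kernel $C$ with $\F(J^2C)\le C$. Define
\[
\chi=\|D\|,\qquad \Gamma_c=\inf\{\Gamma:\ J\chi\le1\}.
\]

\begin{theorem}
\label{T1}
For every $S$, $J\chi=1$ at $\Gamma_c$. If $\Gamma>\Gamma_c$, then $J\chi<1$ and
\[
\limsup_{N\to\infty}q_N(\epsilon)\le\frac{2\chi\epsilon}{(1-J\chi)^2}\qquad(\epsilon>0).
\]
If $0<\Gamma<\Gamma_c$, then $\inf_{\epsilon>0}\liminf_{N\to\infty}q_N(\epsilon)>0$.
\end{theorem}

\begin{theorem}
\label{T2}
For every $S$, $\gamma=\Gamma_c/J$ satisfies
\[
\gamma\ge2-\frac{4\sqrt2}{5\pi S},\qquad
\gamma+\frac1{4S\gamma}+\frac{4-1/\gamma}{32S\gamma^2+1}\le2 .
\]
In particular $\gamma$ lies in $(1.27,1.61)$ for $S=1/2$, in $(1.63,1.84)$ for $S=1$, and in $(1.75,1.90)$ for $S=3/2$.
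\end{theorem}

\begin{theorem}
\label{T3}
As $S\to\infty$,
\[
\frac{\Gamma_c}{J}=2-\Big(\frac{44\sqrt2}{15\pi}-1\Big)\frac1S+O(S^{-2}),
\qquad \frac{44\sqrt2}{15\pi}-1=0.3204\ldots .
\]
\end{theorem}

We set $J=1$ in the proofs.

\subsection{Mean field theory}

\begin{lemma}
We have $1\le\Gamma_c\le2$, $\chi(\Gamma_c)=1$, and $\chi<1$ for $\Gamma>\Gamma_c$.
\end{lemma}

{\it Proof.} Since $D\ge g$, we have $\Gamma_c\ge1$. At $\Gamma=2$, Eq.~(\ref{line}) keeps the norm of every iterate at most $1$, so $\Gamma_c\le2$. By (\ref{scale}), $D(b\,\cdot)$ is a supersolution at $b\Gamma$ when $b>1$. Thus $\chi(b\Gamma)\le\chi(\Gamma)/b$, which gives the last claim.

As $\Gamma\downarrow\Gamma_c$, the equicontinuous kernels $D$ have a locally uniform subsequential limit of norm at most $1$. It is a supersolution at $\Gamma_c$, because correlations on a fixed interval are continuous in $\Gamma$ and $K$. Hence $\chi(\Gamma_c)\le1$.

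Finally suppose $\chi(\Gamma)<1$, and iterate $K_{j+1}=b^2\F(K_j)$ from zero. By (\ref{line}), $\delta_j=\|(K_j-D)_+\|$ obeys
\[
\delta_{j+1}\le(b^2-1)\chi+\frac{b^2\chi^2\delta_j}{1-\chi\delta_j}.
\]
For $b>1$ close to $1$, all $\delta_j$ stay small and the limit $K$ has norm below $1$. By (\ref{scale}), $b^{-2}K(\cdot/b)$ solves the one-spin equation at $\Gamma/b$. Therefore $\Gamma>\Gamma_c$, and so $\chi(\Gamma_c)=1$. $\square$

Extend $H$ to the space of $nN$ Pauli spins. For any longitudinal fields the ground state is unique and positive, by the Perron-Frobenius theorem. It is therefore symmetric within each site and belongs to the spin-$S$ sector. So the extension does not change ground state energies. On the extended space define
\[
\phi_N(\lambda)=\frac1N\E\ln\E_{\bf h}{\rm Tr}\,e^{-\beta(H-{\bf h}\cdot{\bf x})},
\]
where the $h_i$ are independent centered Gaussians of variance $\lambda/\beta$. The average $\E_{\bf h}$ adds the constant kernel $\lambda/\beta$ at each site. The Appendix proves the following saddle point equations.

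\begin{proposition}
\label{sp}
Fix $\beta$ and $\lambda\ge0$. Every sequence of sizes has a subsequence for which there are a number $q\ge0$, a $2\Gamma$-Lipschitz kernel $C\ge0$ on the circle, and a random variable $h$ with the properties below. Let $m(h)$, $C_h$ and $\chi_h=\|C_h\|$ be the magnetization, truncated correlation and susceptibility of (\ref{weight}) with $K=C+\lambda/\beta$.

(a) $C=\E\,C_h$ and $q=\E\,m(h)^2$.

(b) $\|C\|\le1$.

(c) If $\sup_h\chi_h<1$, then $q=0$.

(d) For each $\lambda'\ge0$, $\phi_N(\lambda')-\phi_N(\lambda)\ge\frac12(\lambda'-\lambda)(\beta q+\|C\|)-o(1)$.
\end{proposition}

\subsection{Location of the transition}

To prove Theorem \ref{T1}, put
\[
U_N(\lambda)=\frac1N\E\max_\psi\Big[\frac\lambda2\sum_i\la x_i\ra^2_\psi-\la H\ra_\psi+E_0\Big].
\]
Since $x_i^2\le n$, the definitions give
\begin{equation}
\tfrac\lambda2q_N(\epsilon)\le U_N(\lambda)+\epsilon,\qquad U_N(2\lambda)\le\lambda q_N(n\lambda).
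\label{Uq}
\end{equation}
We also have
\begin{equation}
\beta U_N(\lambda)-n\ln2\le\phi_N(\lambda)-\phi_N(0)\le\beta U_N(2\lambda)+(n+1)\ln2 .
\label{Uphi}
\end{equation}
For the left side, bound the trace below by the maximizing state and do the Gaussian average. For the right side, bound the trace by $2^{nN}$ times its largest term, and use ${\bf h}\cdot{\bf m}\le\lambda|{\bf m}|^2+|{\bf h}|^2/4\lambda$.

\subsubsection{Paramagnetic side}

Let $\Gamma>\Gamma_c$ and $0<\lambda<(1-\chi)^2/\chi$, and take the objects of Proposition \ref{sp}. Cut the circle at $\pm\beta/2$. Apply Lemma \ref{comp} with the free interval and the kernel $\min(K,D)$ as reference system. The reference correlations are at most $\F(D)=D$.

The remainder $\Delta$ consists of the bonds across the cut, for which $\tanh\Delta\le1$, and of the kernel $(K-D)_+(u-v)$, with $K$ extended periodically. Put $\delta=\int_{-\beta/2}^{\beta/2}(C-D)_+$. For fixed $u$, the integral of this kernel over $v$ is at most $\delta+\lambda+\int_{|w|\ge\beta/2-|u|}D$. The lemma therefore gives, for every $h$,
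\begin{equation}
\int_{-\beta/2}^{\beta/2}(C_h-D)_+\le\theta\chi_h,\qquad\theta=\chi(\delta+\lambda)+\epsilon_\beta,
\label{key}
\end{equation}
where
\[
\epsilon_\beta=2D(\beta/2)+\int du\,D(u)\int_{|w|\ge\beta/2-|u|}dw\,D(w)\longrightarrow0\quad(\beta\to\infty).
\]

Average (\ref{key}) over $h$. By (a) and (b), $\delta\le\theta\|C\|\le\theta$. Hence $\theta\le(\chi\lambda+\epsilon_\beta)/(1-\chi)$, which is less than $1-\chi$ for large $\beta$. Using (\ref{key}) again,
\[
\sup_h\chi_h\le\frac{\chi}{1-\theta}<1 .
\]
So $q=0$ by (c).

Now (d) with $\lambda'=0$ and (\ref{Uphi}) give $\limsup_NU_N(\lambda)\le(\lambda/2+n\ln2)/\beta$. Letting $\beta\to\infty$ shows that $U_N(\lambda)\to0$. The bound in Theorem \ref{T1} follows from (\ref{Uq}) as $\lambda\uparrow(1-\chi)^2/\chi$.

\subsubsection{Spin glass side}

Suppose $\inf_\epsilon\liminf_Nq_N(\epsilon)=0$. For each $k$ choose $\lambda_k>0$ and a sequence of sizes with $q_N(n\lambda_k)\le1/k$. Apply Proposition \ref{sp} at $\lambda=0$, with $\lambda'=\lambda_k$ in (d). Together with (\ref{Uq}) and (\ref{Uphi}) it gives
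\[
q\le\frac2k+\frac{2(n+1)\ln2}{\beta\lambda_k}.
\]
We can thus choose $\beta_k\to\infty$ so that $q_k\to0$.

By (a), $C_k(t)+q_k$ is an average of untruncated correlations in a field. By Griffiths' inequalities it dominates the zero-field correlation with kernel $C_k$ on any free interval shorter than $\beta_k$. A subsequence of the $C_k$ converges locally uniformly. Its limit is a supersolution, and has norm at most $1$ by (b). Hence $\Gamma\ge\Gamma_c$. This proves Theorem \ref{T1}.

\subsection{Equation of motion at the critical point}

From now on $\Gamma=\Gamma_c$ and $K=D$, so $\|D\|=1$ and $0\le\hat D\le1$. Define
\begin{gather*}
d=D(0),\qquad I=\int D^2,\qquad\tau=\la\sigma^x_\alpha\ra=1-2\rho,\\
f_\pm(u)=\sqrt n\la x(u)\sigma^\pm_\alpha(0)\ra,\qquad
Q(u,v)=\la x(u)x(v)P_\alpha(0)\ra-\rho D(u-v).
\end{gather*}
Then $f_++f_-=D$ and $f_-(u)=f_+(-u)$. In particular $\int f_\pm=1/2$ and $\int Df_\pm=I/2$.

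Inserting $1-P_\alpha(0)$ cuts line $\alpha$ at time zero and leaves a ferromagnet. Let $s_\pm$ be its spins on the two sides of the cut. The identities $\sigma^z(1-P)=\sigma^+$ and $\sigma^z(1-P)\sigma^z=P$ give
\begin{gather*}
\la s_+s_-\ra_{\rm cut}=\frac\rho{1-\rho},\qquad
f_\pm(u)=\sqrt n(1-\rho)\la x(u)s_\pm\ra_{\rm cut},\\
Q(u,v)=(1-\rho)^2\,{\rm Cov}_{\rm cut}\big(x(u)x(v),s_+s_-\big).
\end{gather*}
Thus all these quantities have limits as $L\to\infty$, by monotonicity.

For a zero-field ferromagnet, the inequalities of Ginibre \cite{Gin} and Lebowitz \cite{Leb} state that
\[
\big|\la s_1s_3\ra\la s_2s_4\ra-\la s_1s_4\ra\la s_2s_3\ra\big|
\le{\rm Cov}(s_1s_2,s_3s_4)
\le\la s_1s_3\ra\la s_2s_4\ra+\la s_1s_4\ra\la s_2s_3\ra .
\]
Summing over lines in the cut system yields
\begin{equation}
|f_+(u)f_-(v)-f_-(u)f_+(v)|\le nQ(u,v)\le f_+(u)f_-(v)+f_-(u)f_+(v).
\label{Q}
\end{equation}

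Next write (\ref{weight}) as an average over a Gaussian field of covariance $D$. Differentiate with respect to the time of the insertion $\sigma^+_\alpha$, use $[\sigma^z,\sigma^+]=\sigma^x$, and integrate the field by parts. With time reflection this gives
\begin{equation}
(2\Gamma\pm\partial_u)f_\pm(u)=\tau\delta(u)+\tau(D*D)(u)-2\int Q(u,v)D(v)\,dv .
\label{eom}
\end{equation}
The delta function arises when the insertion passes $x(u)$. Subtracting the two equations gives $D'=-2\Gamma(f_+-f_-)$. Adding them shows that $(4\Gamma^2-\partial_u^2)D$ is $4\Gamma$ times the right side.

Introduce
\[
Y(u)=\frac InD(u)-2\int Q(u,v)D(v)\,dv,\qquad\kappa=\int Y .
\]
The upper bound in (\ref{Q}) gives $Y\ge0$, so $|\hat Y|\le\kappa$. In Fourier space the second-order equation reads $(\omega^2/4\Gamma+\Gamma+I/n-\tau\hat D)\hat D=\tau+\hat Y$. Setting $\omega=0$, and then substituting back, we obtain two exact relations:
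\begin{gather}
\Gamma=2-4\rho-\frac In+\kappa,\label{E1}\\
\frac{\omega^2}{4\Gamma}\hat D=\tau(1-\hat D)^2+\hat Y-\kappa\hat D.\label{E2}
\end{gather}

\subsection{Bounds for every spin}

\subsubsection{Lower bound}

Remove from the segment covering $(\alpha,0)$ its part at positive times, together with the attached link. Dropping the exclusion that this part imposed gives
\[
\rho\le\frac1n\int_0^\infty g\,(D*f_-).
\]
Put $M=D*D$, so that $M\le M(0)=I$. Since $f_-=(D+D'/2\Gamma)/2$, integration by parts gives
\[
n\rho\le\int_0^\infty gM-\frac I{4\Gamma}\le\frac I{4\Gamma}.
\]

By (\ref{E2}), $\omega^2\hat D/4\Gamma\le(1-\hat D+\kappa/2)^2$. Hence the set $\{\hat D>y\}$ has length at most $4\sqrt{\Gamma/y}\,(1-y+\kappa/2)$, and
\[
I=\frac1{2\pi}\int_0^12y\,|\{\hat D>y\}|\,dy\le\sqrt\Gamma\Big(\frac{16}{15\pi}+\frac{4\kappa}{3\pi}\Big).
\]
Insert both estimates in (\ref{E1}), and use $\sqrt\Gamma+1/\sqrt\Gamma\le3/\sqrt2$ on $[1,2]$. The result is
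\[
\Gamma\ge2-\frac{8\sqrt2}{5\pi n}+\kappa\Big(1-\frac{2\sqrt2}{\pi n}\Big)\ge2-\frac{8\sqrt2}{5\pi n}.
\]

\subsubsection{Upper bound}

The lower bound in (\ref{Q}) gives $n\int Q(u,v)\,dv\ge|D'(u)|/4\Gamma$. Since $d\ge1$,
\[
\frac In-\kappa=2\iint D(u)Q(u,v)\,du\,dv\ge\frac1{2n\Gamma}\int D|D'|\ge\frac1{2n\Gamma}.
\]

To bound $\rho$ below, keep in (\ref{loop}) only the loops made of one segment and one link. We have $D\ge g$. Also $\nu=n^{-1}\int Df_+=I/2n\le1/2$, because $I\le d\le n$. Therefore
\[
\rho\ge\frac1n\int_0^\infty t\,g(t)^2\Big(1-\rho-\frac t2\Big)dt
=\frac{1-\rho-1/4\Gamma}{16n\Gamma^2}.
\]
So $4\rho\ge(4-1/\Gamma)/(16n\Gamma^2+1)$, and (\ref{E1}) gives the second inequality of Theorem \ref{T2}.

Its left side increases for $\gamma\ge3/2$, where the derivative is at least $1-1/(2\gamma^2)-1/(2\gamma^3)$. At $(S,\gamma)=(1/2,1.61)$ it equals $1.61+0.310559\ldots+0.079552\ldots>2$. At $(1,1.84)$ and $(3/2,1.90)$ it exceeds $2.007$. This proves Theorem \ref{T2}.

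\subsection{Expansion at large spin}

Let $n\ge2$. Theorem \ref{T2} gives $\Gamma\ge3/2$ and $\Gamma=2+O(1/n)$. Each further segment of a walk costs a factor $\|g\|\|D\|\le2/3$, and $D\le G\le1+\|G\|\le3$. So the number $k$ of segments and their total length $\ell$ have moments under $w$ that are bounded uniformly in $n$. This holds whether an endpoint is fixed or integrated. Since $A\le1$, it follows that $\rho,\nu=O(1/n)$.

In $D$, $\rho$ and $\la xxP_\alpha\ra$, at most one segment has a prescribed line. Two given segments thus share a line in a fraction $1/n$ of the labelings. The average of $1-A$ over labelings is therefore at most a constant times $(k^2+\ell)/n$. Consequently, replacing $A$ by $1$ causes an error $O(1/n)$ in $D$, in both $L^1$ and $L^\infty$. It causes an error $O(1/n)$ in $n\rho$, and also in $n\iint D(u)\la x(u)x(v)P_\alpha(0)\ra\,du\,dv$.

We now evaluate the Wick values. Put $V=D+D*G*D$. The segment covering $(\alpha,0)$ has its ends joined by $V/n$, so
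\[
2n\rho=\int|t|\,g(t)V(t)\,dt+O(1/n).
\]
Use $g*g=(|t|+1/2\Gamma)g$, $G-g=g*V*g$ and $g*V=G*D$. The integral is then $G(0)-1-(2\Gamma)^{-1}\int DG$, and hence
\begin{equation}
2n\rho=d-1-\frac I{2\Gamma}+O(1/n).
\label{rho}
\end{equation}

In $\la x(u)x(v)P_\alpha(0)\ra$ the point $(\alpha,0)$ is covered either by a loop or by the walk from $u$ to $v$. The first case cancels $\rho D(u-v)$ to the stated accuracy. In the second case, splitting the walk at that point gives $n^{-1}[G_+(u)G_-(v)+G_-(u)G_+(v)]$. Here $G_\pm$ are the Wick values of $f_\pm$, so $G_++G_-=G$ and $\int G_\pm=\|G\|/2$. Thus
\[
2n\iint D(u)Q(u,v)\,du\,dv=\|G\|\int DG+O(1/n)=I+O(1/n),
\]
which says that $\kappa=O(n^{-2})$.

For large $n$, Eq.~(\ref{E2}) now implies $\hat D>0$ and
\[
\Big|\,|\omega|\sqrt{\hat D/4\Gamma\tau}-(1-\hat D)\Big|\le\sqrt{2\kappa/\tau}=O(1/n).
\]
So $|\{\hat D>y\}|=4\sqrt{\Gamma\tau/y}\,[1-y+O(1/n)]$ uniformly for $0<y<1$. To leading order this is the critical Gaussian profile familiar from Refs.~\onlinecite{MH} and \onlinecite{YSR}. Integrate it against $1/2\pi$ and $y/\pi$, and use $\Gamma\tau=2+O(1/n)$:
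\[
d=\frac{8\sqrt2}{3\pi}+O(1/n),\qquad I=\frac{16\sqrt2}{15\pi}+O(1/n).
\]
Finally, (\ref{E1}) and (\ref{rho}) give
\[
\Gamma_c=2-\frac{2d-2+I/2}{n}+O(n^{-2})
=2-\Big(\frac{88\sqrt2}{15\pi}-2\Big)\frac1n+O(n^{-2}).
\]
With $n=2S$ this is Theorem \ref{T3}.

\section{Conclusions}
\label{conc}

For every spin, the transverse SK model has a single zero-temperature transition, located exactly by a one-spin equation. No first-order transition preempts the instability of the paramagnet. The static value $2J$ is never attained at finite $S$. It is approached as $S\to\infty$, in line with the expectation of Ref.~\onlinecite{Tak}, and the deficit is $0.3204\ldots J/S$ to leading order.

For $S=1/2$ the proved paramagnetic range grows from $\Gamma>4J$ to the optimal range $\Gamma>\Gamma_c$, and $\Gamma_c<1.61J$. The explicit interval is still much wider than the spread of the numerical estimates. Truncating the expansion of $J/\Gamma_c$ at first order gives $\Gamma_c\approx1.51J$ at $S=1/2$, but this is only an extrapolation.

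Order in the glass phase was established for states of vanishing excitation energy density. We have not treated the order parameter at $\Gamma=\Gamma_c$ itself. Nor have we treated positive temperature for $S>1/2$, where the sectors of smaller spin in the extended space would contribute.

\appendix*
\section{Proof of the saddle point equations}

We prove Proposition \ref{sp} by the cavity method, using standard results from Ref.~\onlinecite{Pan}. Add diagonal couplings so that $W=(J_{ij})$ is a Gaussian orthogonal matrix. This changes $\phi_N$ by $o(1)$. For replicas $a,b$ write $R_{ab}(t,s)=N^{-1}{\bf x}^a(t)\cdot{\bf x}^b(s)$. We pass to subsequences whenever needed.

\subsection{Perturbation}

Let $k_p(t)=\cosh[p(\beta/2-|t|)]/\cosh(p\beta/2)$. With independent standard Gaussians $g_{i_1\ldots i_p}$, define
\[
\ell_p=\iint k_p(t-s)R_{11}(t,s)\quad(p\ge0),\qquad
A_p=\frac{\sqrt N}{(nN)^{p/2}}\sum g_{i_1\ldots i_p}\int x_{i_1}\cdots x_{i_p}\quad(p\ge1).
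\]
Add $\eta\sum_{p\le N}2^{-p}(u_pN\ell_p+v_pA_p)$ to the exponent of the path integral, with $\eta=N^{-1/8}$ and $A_0=0$. For $u_p,v_p\in[0,3]$ this changes $\phi_N$ by $o(1)$.

We use the usual convexity estimate (Ref.~\onlinecite{Pan}, Sec.~3.2). Suppose the exponent contains a term $uB$, with $|\E\la B\ra|\le a$ and $\E|\ln Z-\E\ln Z|\le b\le a$ for $u\in[0,3]$. Then
\[
\int_1^2\E\la|B-\E\la B\ra|\ra\,du=O(\sqrt a+\sqrt{ab}).
\]
Here $b=O(\sqrt N)$, while $a$ is of order $N\eta$ for the $\ell_p$ terms and $N\eta^2$ for the $A_p$ terms. We can therefore fix $N$-dependent values $u_p,v_p\in[1,2]$ for which every $\ell_p$ and every $A_p/(N\eta)$ concentrates.

The term $\ell_p$ arises from one oscillator of frequency $p$ per site, or from a static Gaussian field if $p=0$. So the perturbed measure is a mixture of quantum Gibbs measures. By the spectral representation, $\la B(t)B(0)\ra$ is convex on $[0,\beta]$ and at least $\la B\ra^2$, for every real function $B$ of the $\sigma^z$. For $B={\bf v}\cdot{\bf x}$ its initial slope is $-\frac12\la[B,[H,B]]\ra\ge-2\Gamma|{\bf v}|^2$. Hence
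\begin{equation}
\la[{\bf v}\cdot({\bf x}(t)-{\bf x}(s))]^2\ra\le4\Gamma|t-s|\,|{\bf v}|^2 .
\label{slow}
\end{equation}

\subsection{Form of the overlaps}

Taking ${\bf v}={\bf x}^b(s)/N$ in (\ref{slow}) shows that, for $a\ne b$, $R_{ab}(t,s)$ differs by $o(1)$ in mean square from its time average $R_{ab}$. The same inequality makes $R_{11}(t,s)$ equicontinuous in mean square.

We next show that $R_{11}(t,s)$ becomes a deterministic function of $t-s$. Condition on the static fields and on all spins and oscillators at times $0$ and $\beta/2$. The half paths $\xi(t)={\bf x}(t)$ and $\xi'(t)={\bf x}(-t)$, $0\le t\le\beta/2$, are then independent and identically distributed. Write $\xi_f=\int f\xi$, and let a bar denote the conditional mean.

The kernel coupling the two halves in $\ell_p$ is a positive combination of $e^{-pt}e^{-ps}$ and $e^{pt}e^{ps}$. Project $\ell_p$ onto the functions that are centered in each half. The mean square of the projection is at least a positive constant times $N^{-2}\E\la\|{\rm Cov}\,\xi_f\|_{\rm HS}^2\ra$, where $f=e^{-pt}$ and HS is the Hilbert-Schmidt norm. It tends to zero because $\ell_p$ concentrates. For any two such exponentials it follows that
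\[
N^{-1}(\xi_f\cdot\xi'_{f'}-\bar\xi_f\cdot\bar\xi_{f'})\to0 .
\]
The second term is symmetric in $f,f'$, and the exponentials span a dense subspace of $C[0,\beta/2]$. By equicontinuity, $R_{11}(t,-s)-R_{11}(s,-t)\to0$.

The cut can be placed anywhere. Thus $R_{11}(t+u,t)$, for $0<u\le\beta/2$, is asymptotically unchanged by shifts of $t$ of size at most $u$, and hence by all shifts. The $k_p$ span a dense subspace of the even functions, and every $\ell_p$ concentrates. We conclude that
\[
R_{11}(t,s)\to y(t-s)
\]
for a deterministic function $y\ge0$. It is $2\Gamma$-Lipschitz by the slope bound above. Let $\bar y$ be its time average. Convexity of the perturbed $\phi_N$, whose derivative at $\lambda$ tends to $\beta\bar y/2$, will give (d).

Apply $\la B\ra^2\le\la B(t)B(0)\ra$ to products of $2k$ variables $x_i$ and sum over the sites. This gives $\lim\E\la R_{12}^{2k}\ra\le y(t)^{2k}$ for all $k$. So $|R_{12}|\le\min y$ in the limit.

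Finally, integrate by parts in $A_p$. Its concentration and the form of the overlaps give the Ghirlanda-Guerra identities
\begin{equation}
k\,\E\la\Phi R_{1,k+1}^p\ra=\E\la\Phi\ra\,\E\la R_{12}^p\ra+\sum_{l=2}^k\E\la\Phi R_{1l}^p\ra+o(1).
\label{GG}
\end{equation}
Here $\Phi$ is any bounded function of $k$ replicas and of $W$. Write $r=\lim\E\la R_{12}\ra$.

\subsection{Cavity equations}

Let $\la\cdot\ra'$ be the measure with all terms involving site $N$ removed. The perturbation terms at that site and $W_{NN}$ have vanishing size or variance, and can be dropped. The site then couples to a Gaussian field with covariance $R_{ab}(t,s)+O(1/N)$. Integrating out its path reweights $\la\cdot\ra'$ by a factor that has bounded moments and is at least $1$, by spin-flip symmetry. The forms of the overlaps found above therefore also hold under $\la\cdot\ra'$.

By the Dovbysh-Sudakov theorem (Ref.~\onlinecite{Pan}, Theorem 1.7), the limiting overlaps under $\la\cdot\ra'$ are $R_{ab}=\zeta^a\cdot\zeta^b$ for $a\ne b$. The $\zeta^a$ are independent samples from a random measure $\mathcal G'$ on a Hilbert space. The cavity field thus splits into two parts. One is a static Gaussian field $z(\zeta)$ with covariance $\zeta\cdot\zeta'$. The other is independent for each replica and has covariance $y(t-s)-|\zeta|^2$. Averaging the second part produces the kernel $y-|\zeta|^2+\lambda/\beta$ in (\ref{weight}).

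The cavity averages converge to those of this limiting description. This follows by truncating the normalization and approximating its inverse by polynomials, as in Ref.~\onlinecite{Pan}, Theorem 1.3. Hence the full system is described by the measure $\mathcal G\propto Z\mathcal G'$, where $Z$ is the one-site partition function in the field $z(\zeta)$.

A measure satisfying (\ref{GG}) is concentrated on the sphere $|\zeta|^2=q$, where $q$ is the top of the support of $R_{12}$ (Ref.~\onlinecite{Pan}, Theorem 2.15). Therefore $r\le q\le\min y$. Set $C=y-q\ge0$. Then $\beta\bar y=\beta q+\|C\|$, which proves (d). Given the $\zeta^a$, the cavity paths are independent with law (\ref{weight}), where $K=C+\lambda/\beta$ and the field is $z_a=z(\zeta^a)$. Let $m_a=m(z_a)$.

By symmetry among the sites, for $a\ne b$,
\begin{equation}
\E[m_am_b\mid\text{all overlaps}]=R_{ab},\qquad
\E[C_{z_a}(t)+m_a^2\mid\text{all overlaps}]=y(t).
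\label{cav}
\end{equation}
Now sample $\zeta^2$ from $\mathcal G$ conditioned on $R_{12}>q-\epsilon$. The required weight is a function of the infinite overlap array. So (\ref{cav}) gives $\E\,m_1m_2=q+O(\epsilon)$ under this law.

Normalize $Z$ to be $1$ at zero field, so that $Z\ge1$. The law of the pair is then bounded by $Z(z_1)Z(z_2)$ times the corresponding law for $\mathcal G'$, which is independent of $z$. Hence $\E|z_1-z_2|=O(\sqrt\epsilon)$. Since $m$ is bounded and Lipschitz, $\E\,m_1^2=q$. With (\ref{cav}) this proves (a), for $h=z_1$.

\subsection{Stability}

We show that $\chi_*=\beta(\bar y-r)$ is at most $1$, an analogue of Plefka's condition.\cite{Ple} This implies (b), because $\|C\|=\beta(\bar y-q)\le\chi_*$.

Let ${\bf X}^a$ be the time average of ${\bf x}^a$. For nonreal $\omega$ put
\[
T_{ab}=N^{-1}{\bf X}^a\cdot(\omega-W)^{-1}{\bf X}^b .
\]
Let $t_1$ and $t_2$ be the limits of $\E\la T_{11}\ra$ and $\E\la T_{12}\ra$. Integrate by parts in $W$ in the identity
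\[
\omega T_{ab}-N^{-1}{\bf X}^a\cdot{\bf X}^b=N^{-1}{\bf X}^a\cdot W(\omega-W)^{-1}{\bf X}^b .
\]
The derivative of the resolvent gives $sT_{ab}+o(1)$. Here $s(\omega)$ is the Stieltjes transform of the semicircle law, so $\omega-s=1/s$. The derivative of the weight of replica $l$ gives
\[
N^{-2}\int\big[{\bf X}^a\cdot{\bf x}^l(t)\big]\big[{\bf x}^l(t)\cdot(\omega-W)^{-1}{\bf X}^b\big]dt .
\]
Up to $o(1)$ this is $\beta R_{al}T_{lb}$ for $l\ne a$, and $\beta\bar yT_{ab}$ for $l=a$. Each normalization gives the same term for a new replica, with a minus sign. In the limit,
\begin{align*}
t_1/s&=\bar y+\beta\big(\bar yt_1-\E\la R_{12}T_{12}\ra\big),\\
t_2/s&=r+\beta\big(\bar yt_2+\E\la R_{12}T_{22}\ra-2\E\la R_{13}T_{32}\ra\big).
\end{align*}
By (\ref{GG}), $\E\la R_{12}T_{22}\ra=rt_1$ and $2\E\la R_{13}T_{32}\ra=rt_2+\E\la R_{12}T_{12}\ra$. Subtracting the two equations gives
\[
\beta(t_1-t_2)\,(1/s-\chi_*)=\chi_* .
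\]

The function $t_1-t_2$ is the limit of $N^{-1}\E\,{\rm Tr}[(\omega-W)^{-1}{\rm Cov}\,{\bf X}]$. It is the Stieltjes transform of a finite measure on $[-2,2]$, since the norm of $W$ tends to $2$. The identity therefore extends to real $\omega>2$. There $1/s$ takes every value above $1$, so $\chi_*>1$ would give $0=\chi_*$. Hence $\chi_*\le1$.

\subsection{Vanishing of the order parameter}

We have $\partial_h\ln Z=\beta m$ and $m'=\chi_h$. Integration by parts in $z$, followed by (\ref{cav}), gives
\begin{align*}
\E\,m_1z_1&=\beta q\bar y-\beta\E R_{12}^2,\\
\E\,m_1z_2&=\beta r\bar y+\beta qr-2\beta\E R_{13}R_{23}.
\end{align*}
By (\ref{GG}), $2\E R_{13}R_{23}=r^2+\E R_{12}^2$. The difference of the two lines is thus $(q-r)\chi_*$.

Suppose $\bar\chi=\sup_h\chi_h<1$. Since $0\le m'\le\bar\chi$,
\[
q-r=\tfrac12\E(m_1-m_2)^2\le\tfrac12\bar\chi\,\E(m_1-m_2)(z_1-z_2)=\bar\chi\chi_*(q-r).
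\]
This forces $r=q$, so $R_{12}=q$ almost surely. As $m(0)=0$, we then have
\[
q=\E\,m_1^2\le\bar\chi\,\E\,m_1z_1=\bar\chi\chi_*q .
\]
Hence $q=0$, which proves (c).

\end{document}
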